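# Dense polyhedral complexes in double dimension

Claude

*Autonomous unpublished manuscript*

**Abstract** A simplicial $k$–complex which embeds in $\mathbb R^{2k}$ satisfies the Grünbaum–Kalai–Sarkaria inequality $f_k\le (k+2)f_{k-1}$. We show that this inequality does not extend to polyhedral complexes, whatever constant is put in place of $k+2$. For each $k\ge5$ there are arbitrarily large polyhedral $k$–complexes, PL embedded in $\mathbb R^{2k}$, with $f_k>f_{k-1}^{\,1+1/(k+C)}$, where $C$ is an absolute constant. Even without an embedding the exponent cannot exceed $1+1/k$. The examples are made from large polygons whose mod 2 cycles are polynomials of restricted degree.

**AMS Classification** 57Q35, 52B05; 05E45, 52B70, 94B05

**Keywords** Polyhedral complex, face numbers, van Kampen obstruction, Reed–Muller code

## 1 Introduction

Polyhedral complexes are cell complexes assembled from polytopes so that any two cells meet in a common face. In dimension one they are the simple graphs, and Euler's formula shows that a planar one has at most three times as many edges as vertices. Write $f_j$ for the number of $j$–cells. For a *simplicial* $k$–complex embedded in $\mathbb R^{2k}$ the corresponding bound is
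$$f_k\le (k+2)f_{k-1},\tag{$*$}$$
conjectured by Grünbaum, Kalai and Sarkaria [5, 9]. It was proved for PL embeddings by Adiprasito [1], see also [2], and has recently been extended to all simplicial complexes whose mod 2 van Kampen obstruction vanishes [17].

The inequality belongs with Kalai's generalised upper bound theorem for simplicial polytopes [8]. Kalai has conjectured extensions of that theorem in two directions: from convexity to mere embeddability [9], and from simplexes to general cells (see [7, section 4]). In the second direction Hinman has proved sharp linear inequalities between face numbers for all polytopes [6] and for shellable strongly regular spheres [7]. This paper concerns the problem where the two directions meet. *Does $(*)$, or any bound $f_k\le C_kf_{k-1}$, hold for polyhedral complexes embedded in $\mathbb R^{2k}$?* We know of no earlier example violating even $(*)$.

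Our main result is that there is no such bound for any $k\ge5$. We construct PL embedded complexes with $f_k>f_{k-1}^{\,1+1/(k+24000)}$. Wegner's extension of the Kruskal–Katona theorem [14] gives $f_k\le f_{k-1}^{\,1+1/k}$ for every polyhedral complex, so the excess of our exponent over $1$ is asymptotically best possible as $k\to\infty$. The ratio $f_k/f_{k-1}$ remains unbounded in ambient dimension about $11k/6$. For $k=2,3,4$ we show that the mod 2 theorem of [17] has no polyhedral analogue, but we do not decide the problem for genuine embeddings in these three dimensions.

The heart of the proof is a 2–complex, with far more polygons than edges, whose mod 2 van Kampen obstruction is zero. Its polygons are indexed by a vector space over $\mathbb F_2$. The edges force each 2–cycle to be a polynomial of degree little more than half the dimension. The crossings between two cycles are then counted by polynomials of very low degree, and the vertices force these to vanish. This use of degree is akin to the Croot–Lev–Pach lemma [3] and its application to matrix rigidity by Dvir and Edelman [4]. To pass to a genuine embedding we use Parsa's discovery [12] that the join of two complexes with zero mod 2 obstruction embeds in double dimension.

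Section 2 collects what we need about van Kampen's obstruction. Section 3 contains the linear algebra, and section 4 uses it to build the 2–complex. The main theorem is proved in section 5, and section 6 lists some questions.

## 2 The van Kampen obstruction

All complexes are finite. A *polyhedral complex* is a regular cell complex in which each closed cell, with its faces, is isomorphic to a convex polytope, and the intersection of any two closed cells is a single closed cell or is empty. Barycentric subdivision gives it a PL structure. An embedding is not required to be linear on cells.

The *join* $X*Y$ has cells $\sigma*\tau$, where $\sigma$ and $\tau$ are cells of $X$ and $Y$ and one of them may be empty. A join of polytopes is a polytope, and
$$(\sigma*\tau)\cap(\sigma'*\tau')=(\sigma\cap\sigma')*(\tau\cap\tau').$$
So a join of polyhedral complexes is polyhedral. PL embeddings of $X$ in $S^a$ and $Y$ in $S^b$ give a PL embedding of $X*Y$ in $S^{a+b+1}$.

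Let $T$ be a simplicial complex. Its *deleted product* $D(T)$ is the union of the cells $a\times b$, where $a$ and $b$ are disjoint simplexes of $T$. Exchanging the factors is a free involution. Denote the quotient by $\bar D(T)$ and the class of the double cover by
$$w_T\in H^1(\bar D(T);\mathbb F_2).$$

Suppose that $T$ has dimension $k$. Its *van Kampen obstruction* is the pull-back, under the classifying map of this cover, of the generator of $H^{2k}(\mathbb RP^\infty;\mathbb Z)\cong\mathbb Z/2$. That generator is the integral Bockstein of the non-zero mod 2 class of degree $2k-1$. Hence the obstruction is the integral Bockstein of $w_T^{2k-1}$, and its mod 2 reduction is $w_T^{2k}$.

We quote the following classical results of van Kampen, Shapiro and Wu [10, 13, 15]. See Melikhov [11] for this formulation.

**2.1 Theorem** *Let $T$ be a simplicial complex of dimension $k$.*

1. *Map the vertices of $T$ to points in general position in $\mathbb R^{2k}$ and extend linearly over simplexes. Then $w_T^{2k}$ is represented by the cellular cochain which assigns to each unordered pair of disjoint $k$–simplexes the number, mod 2, of points common to their images.*
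2. *If $k\ge3$ and the van Kampen obstruction is zero, then $T$ has a PL embedding in $\mathbb R^{2k}$.* □

The next lemma and its corollary are essentially due to Parsa [12, theorems 1 and 2]. We include a short proof of the form we use.

**2.2 Lemma** *If $w_T^a=0$ and $w_{T'}^b=0$, then $w_{T*T'}^{a+b+1}=0$.*

**Proof** Write a point of $D(T*T')$ as
$$\bigl(tx+(1-t)y,\ t'x'+(1-t')y'\bigr),\qquad x,x'\in T,\quad y,y'\in T'.$$
The three invariant open sets
$$A_0=\{t\ne t'\},\qquad A_1=\{t,t'>0\},\qquad A_2=\{t,t'<1\}$$
cover $D(T*T')$. They map equivariantly to $S^0$, $D(T)$ and $D(T')$, by the sign of $t-t'$, by $(x,x')$ and by $(y,y')$ respectively.

Put $w=w_{T*T'}$. It follows that $w$, $w^a$ and $w^b$ vanish on the quotients $\bar A_0$, $\bar A_1$ and $\bar A_2$ respectively, and so lift to classes relative to these sets. Their product lifts to a class relative to the whole of $\bar D(T*T')$, and is therefore zero. □

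**2.3 Corollary** *If $T$ is a simplicial 2–complex with $w_T^4=0$, then $T*T$ has a PL embedding in $\mathbb R^{10}$.*

**Proof** The join has dimension 5 and $w_{T*T}^9=0$. Its van Kampen obstruction is the Bockstein of this class, so theorem 2.1(2) applies. □

## 3 Polynomials and random subspaces

Let $n$ be a large integer and put
$$m=100n,\qquad \Gamma=\mathbb F_2^m,\qquad p=\lceil 7.95^n\rceil .$$
Every function $\Gamma\to\mathbb F_2$ is uniquely a sum of monomials $x_S=\prod_{a\in S}x_a$ with $S\subset\{1,\dots,m\}$, and so has a *degree*. The functions of degree at most $j$ form the Reed–Muller code $R_j$. We put $R_{-1}=0$.

This section is devoted to the following existence result. The point to notice is that $p$ is exponentially smaller than $8^n$, the size of each $U_i$.

**3.1 Proposition** *For all sufficiently large $n$ there are subspaces $U_i$ and $V_i$ of $\Gamma$, for $i\in\mathbb Z/p$, with $\dim U_i=3n$ and with the following properties.*

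1. *$V_i\cap V_{i+1}=U_i$, and $V_i\cap V_j=0$ if $j\ne i-1,i,i+1$.*
2. *A function $\Gamma\to\mathbb F_2$ which sums to zero over every coset of every $U_i$ lies in $R_{51n}$.*
3. *A function in $R_{2n+5}$ which vanishes on every $V_i$ is zero.*

The subspaces will be chosen at random. Each one imposes linear conditions on the leading term of a polynomial, and we need to know that these conditions accumulate about as fast as a count of dimensions allows. This follows from irreducibility, by the familiar argument that an irreducible object is semistable.

**3.2 Lemma** *Let $M$ be a finite-dimensional irreducible representation of a finite group $G$, and let $L\subset M$ be a subspace of codimension at least $\alpha\dim M$. If $g_1,\dots,g_p$ are independent uniformly random elements of $G$, then*
$$\Pr\bigl(g_1L\cap\dots\cap g_pL\ne0\bigr)\le(1-\alpha)^p\dim M .$$

**Proof** For a subspace $A\subset M$ let $\rho(A)$ be the average, over $g\in G$, of the dimension of the image of $A$ in $M/gL$. The function $\rho$ is $G$–invariant, and
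$$\rho(A+B)+\rho(A\cap B)\le\rho(A)+\rho(B).$$
Let $\lambda$ be the least value of $\rho(A)/\dim A$ for $A\neq0$. Then $\rho-\lambda\dim$ is non-negative and satisfies the same inequality, so the subspaces on which it vanishes are closed under sums. The sum of all of them is non-zero and invariant, and hence equals $M$. Therefore $\lambda=\rho(M)/\dim M\ge\alpha$.

Thus for any fixed $A$ the expected dimension of $A\cap gL$ is
$$\dim A-\rho(A)\le(1-\alpha)\dim A.$$
By induction the expected dimension of $g_1L\cap\dots\cap g_pL$ is at most $(1-\alpha)^p\dim M$, and the result follows. □

The group $GL(\Gamma)$ acts on functions by $(gf)(x)=f(g^{-1}x)$ and preserves degree. So it acts on $M_j=R_j/R_{j-1}$, which has as basis the $x_S$ with $|S|=j$. The next fact is well known.

**3.3 Lemma** *$M_j$ is irreducible for $0\le j\le m$.*

**Proof** For $a\ne b$ let $E_{ab}$ be the operator on $M_j$ obtained by subtracting the identity from the substitution $x_a\mapsto x_a+x_b$. It sends $x_S$ to $x_{(S-\{a\})\cup\{b\}}$ if $a\in S$ and $b\notin S$, and to zero otherwise.

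In a non-zero invariant subspace choose a non-zero element with as few monomials as possible. If it contains two, say $x_S$ and $x_{S'}$, take $a\in S-S'$ and $b\in S'-S$. Then $E_{ab}$ kills $x_{S'}$ but not $x_S$, and sends the monomials which it does not kill to distinct monomials. This contradicts the choice. So the subspace contains one monomial and, by permuting coordinates, contains them all. □

**Proof of proposition 3.1** Let $U$ and $W$ be spanned by the first $3n$ and the first $41n$ coordinate vectors. Choose $g_i,h_i\in GL(\Gamma)$, for $i\in\mathbb Z/p$, independently and uniformly, and define
$$U_i=g_iU,\qquad W_i=h_iW,\qquad V_i=U_{i-1}+W_i+U_i .$$
We show that each of the three properties fails with probability tending to zero.

*Property* (1). Fix $i\ne j$ and list the spaces $U_{i-1},W_i,U_i,U_{j-1},W_j,U_j$, omitting a repeated symbol if there is one. Their dimensions add up to some $r\le94n$. Now $r$ independent uniform vectors of $\Gamma$ are linearly independent with probability at least $1-2^{r-m}$. Our random subspaces are obtained by dividing such vectors into blocks and conditioning on linear independence within each block, which can only raise this probability.

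So the sum of the listed spaces is direct except with probability at most $64^{-n}$. If it is direct for all $i\ne j$, then (1) holds. Since $7.95^2<64$, we have $p^264^{-n}\to0$.

*Property* (2). If $z=\sum z_Sx_S$ and $I=\{1,\dots,3n\}$, then
$$\sum_{u\in U}z(x+u)=\sum_{S\supset I}z_S\,x_{S-I}.$$
So if $z$ has degree $j$ and sums to zero on the cosets of $U$, its class in $M_j$ lies in the subspace $L_j$ spanned by the $x_S$ with $S\not\supset I$. Consequently (2) can fail only if $\bigcap_ig_iL_j\ne0$ for some $j>51n$.

For such $j$,
$$\frac{\operatorname{codim}L_j}{\dim M_j}=\binom j{3n}\Big/\binom m{3n}\ \ge\ \prod_{l=0}^{3n-1}\theta_l,\qquad\text{where }\ \theta_l=\frac{51n-l}{100n-l}.$$
The $\theta_l$ decrease with $l$, and for $0\le l\le 3n$,
$$\theta_l\,\theta_{3n-l}=\frac{2448n^2+l(3n-l)}{9700n^2+l(3n-l)}\ge\frac{2448}{9700}.$$
Hence
$$\Bigl(\prod_{l=0}^{3n-1}\theta_l\Bigr)^2\ge\prod_{l=0}^{3n-1}\theta_l\,\theta_{3n-l}\ge\Bigl(\frac{2448}{9700}\Bigr)^{3n}\ge 7.9^{-2n},$$
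because $(9700/2448)^3<62.3<7.9^2$. Lemmas 3.2 and 3.3 therefore apply with $\alpha=7.9^{-n}$. Summing over $j$, and using $\sum_j\dim M_j=2^m$, we find that (2) fails with probability at most
$$2^{100n}\exp\bigl(-(7.95/7.9)^n\bigr),\tag{$**$}$$
which tends to zero.

*Property* (3). A function of degree $j$ which vanishes on $W$ has its class in the subspace $L'_j\subset M_j$ spanned by the $x_S$ with $S\not\subset\{1,\dots,41n\}$. Since $W_i\subset V_i$, property (3) can fail only if $\bigcap_ih_iL'_j\ne0$ for some $0\le j\le2n+5$.

For such $j$, and for large $n$,
$$\frac{\operatorname{codim}L'_j}{\dim M_j}=\binom{41n}j\Big/\binom mj\ \ge\ \Bigl(\frac{39n-5}{98n-5}\Bigr)^{2n+5}\ge\ 0.39^{\,2n+5}\ \ge\ 7.9^{-n},$$
because $0.39^2>1/7.9$. So the probability of failure is again bounded by $(**)$. □

## 4 A complex of polygons

Fix subspaces as in proposition 3.1, with $n$ large enough that $p\ge4$. We define a coset complex $K$ as follows.

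- For each $i\in\mathbb Z/p$ and each coset $x+V_i$ there is a vertex $v_i(x)$, said to have *type* $i$.
- For each $i$ and each coset $x+U_i$ there is an edge $e_i(x)$ joining $v_i(x)$ to $v_{i+1}(x)$. This makes sense because $U_i\subset V_i\cap V_{i+1}$.
- For each $x\in\Gamma$ there is a $p$–gon $P_x$ with sides $e_0(x),\dots,e_{p-1}(x)$.

Put
$$N=2^{100n},\qquad q=\lfloor 8^n/p\rfloor ,$$
and note that $q\to\infty$ with $n$.

**4.1 Proposition** *$K$ is a polyhedral complex with $f_2=N$ and $f_0\le f_1\le N/q$.*

**Proof** The vertices of $P_x$ have different types, so $P_x$ is an embedded polygon. We use property 3.1(1) to check intersections.

If $P_y$ contains both ends of $e_i(x)$, then $x+y\in V_i\cap V_{i+1}=U_i$, so $e_i(x)=e_i(y)$ is a side of $P_y$. Thus there are no multiple edges, and an edge meets a polygon in a face or not at all. If $P_x$ and $P_y$ share vertices of two non-consecutive types $i$ and $j$, then $x+y\in V_i\cap V_j=0$. So distinct polygons which meet have in common just one vertex or just one side.

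Finally $f_1=pN/8^n\le N/q$, and $f_0\le f_1$ since $U_i\subset V_i$. □

Represent the types by $0,1,\dots,p-1$, and divide each $P_x$ into the triangles
$$\Delta_i(x)=\{v_0(x),v_i(x),v_{i+1}(x)\},\qquad 1\le i\le p-2 .$$
The ends of a diagonal determine its polygon, so this gives a simplicial complex $T$ triangulating $K$.

**4.2 Theorem** *The mod 2 van Kampen obstruction $w_T^4$ is zero.*

Since the coefficients form a field, we have to show that $w_T^4$ vanishes on each mod 2 cellular 4–cycle $c$ of $\bar D(T)$. We start by describing such a cycle in terms of $\Gamma$.

Regard $c$ as a symmetric function $c(a,b)$ of two triangles of $T$, with $c(a,b)=0$ whenever $a$ meets $b$. For every edge $e$ of $T$ and every triangle $b$ we have
$$\sum_{a\supset e}c(a,b)=0 .$$
If $e$ misses $b$, this is the cycle condition at the cell $e\times b$. If $e$ meets $b$, every term is zero.

A diagonal lies in exactly two triangles. Taking $e$ to be a diagonal therefore shows that $c(a,b)$ depends on $a$ only through the polygon containing it. By symmetry the same holds for $b$. So we may write $c(a,b)=c(x,y)$ for $a\subset P_x$ and $b\subset P_y$. This function on $\Gamma\times\Gamma$ has two properties.

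**(a)** *$c(x,x+\gamma)=0$ whenever $\gamma$ lies in some $V_i$.*

Indeed $P_x$ and $P_{x+\gamma}$ then share a vertex, and so contain triangles which meet.

**(b)** *$c$ is a polynomial of total degree at most $102n$.*

The polygons containing $e_i(x)$ are indexed by the coset $x+U_i$, and each has one triangle on this edge. Taking $e=e_i(x)$ shows that each function $c(\,\cdot\,,y)$ sums to zero on all these cosets. By 3.1(2) it lies in $R_{51n}$. By symmetry so does each $c(x,\,\cdot\,)$, and hence $c\in R_{51n}\otimes R_{51n}$.

The key step is that (b) spreads the vanishing in (a), in averaged form, to every $\gamma$.

**4.3 Lemma** *For every $\varphi\in R_5$ and every $\gamma\in\Gamma$,*
$$\sum_{x\in\Gamma}\varphi(x)\,c(x,x+\gamma)=0 .$$

**Proof** Fix $\varphi$ and denote the sum by $F(\gamma)$. By (b), the summand is a polynomial in $(x,\gamma)$ of total degree at most $102n+5$. Write it as a sum of square-free monomials $x_S\gamma_{S'}$. The sum of $x_S$ over $\Gamma$ is $2^{m-|S|}$, which is zero mod 2 unless $|S|=m=100n$. Therefore $F\in R_{2n+5}$.

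By (a), $F$ vanishes on every $V_i$. So $F=0$ by 3.1(3). □

It remains to express the obstruction through sums of this kind, which we do by choosing the order of the vertices suitably.

**Proof of theorem 4.2** Choose linear coordinates on each quotient $\Gamma/V_i$. Order the vertices of $T$ first by type, and within type $i$ lexicographically in these coordinates, with $0<1$.

Suppose that $\gamma\notin V_i$, and let $\ell$ be the first coordinate function of $\Gamma/V_i$ which is non-zero on $\gamma$. For every $x$, this is the first coordinate in which $v_i(x)$ and $v_i(x+\gamma)$ differ. Hence
$$v_i(x)<v_i(x+\gamma)\iff\ell(x)=0 .$$
A comparison between vertices of different types does not depend on $x$ at all. We conclude that, *for fixed $i$ and $j$ and fixed $\gamma$ outside all the $V_l$, the indicator functions of $v_i(x)<v_j(x+\gamma)$ and of the opposite inequality have degree at most one in $x$.*

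Place the vertices, in this order, on the moment curve $t\mapsto(t,t^2,t^3,t^4)$ in $\mathbb R^4$. Any five points of the curve are affinely independent, and the affine dependence among any six has alternating signs. So two triangles with disjoint vertex sets have one common point if their vertices alternate along the curve, and none otherwise. By theorem 2.1(1),
$$\langle w_T^4,c\rangle=\sum c(a,b),$$
where the sum is over the ordered pairs of triangles $a=\{a_0,a_1,a_2\}$ and $b=\{b_0,b_1,b_2\}$ with
$$a_0<b_0<a_1<b_1<a_2<b_2 .$$
Each unordered crossing pair occurs exactly once in this sum.

Write $a=\Delta_i(x)$ and $b=\Delta_j(x+\gamma)$, and group the terms according to $(i,j,\gamma)$. If $\gamma$ lies in some $V_l$, every term of the group is zero by (a). Otherwise the indicator function of the five inequalities is a product of five functions of $x$ of degree at most one. Call it $\varphi_{i,j,\gamma}\in R_5$. The group then contributes
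$$\sum_{x\in\Gamma}\varphi_{i,j,\gamma}(x)\,c(x,x+\gamma),$$
which is zero by lemma 4.3. Thus $\langle w_T^4,c\rangle=0$ for every cycle $c$. □

## 5 Embedded complexes

**5.1 Main theorem** *For each $k\ge5$ there are arbitrarily large $k$–dimensional polyhedral complexes $X$, PL embedded in $\mathbb R^{2k}$, such that*
$$f_k(X)>f_{k-1}(X)^{\,1+1/(k+24000)} .$$
*In particular the ratio $f_k/f_{k-1}$ is unbounded on such complexes.*

**Proof** Let $K$, $N$ and $q$ be as in section 4. Let $Q$ be a set of $q$ points, and define
$$X=K*K*\underbrace{Q*\dots*Q}_{k-5}.$$
This is a polyhedral complex of dimension $k$. By theorem 4.2 and corollary 2.3, $K*K$ has a PL embedding in $S^{10}$. Since $Q$ embeds in $S^1$, the join $X$ has a PL embedding in $S^{2k}$. It is a proper subset of the sphere, and so embeds in $\mathbb R^{2k}$.

A $k$–cell of $X$ is a join of top-dimensional cells. A $(k-1)$–cell has an edge in one copy of $K$, or the empty set in one copy of $Q$, and top-dimensional cells elsewhere. So by proposition 4.1,
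$$f_k(X)=N^2q^{k-5},\qquad f_{k-1}(X)\le\frac{k-3}{q}\,f_k(X).$$

Now $q$ is asymptotic to $(8/7.95)^n=(1+1/159)^n$, and
$$\Bigl(1+\frac1{159}\Bigr)^{120}>1+\frac{120}{159}+\binom{120}2\frac1{159^2}>2.$$
Hence $N\le q^{12000}$ for large $n$, and so $f_{k-1}(X)\le f_k(X)\le q^{k+23995}$. For large $n$ it follows that
$$\frac{f_k(X)}{f_{k-1}(X)}\ \ge\ \frac q{k-3}\ >\ q^{(k+23995)/(k+24000)}\ \ge\ f_{k-1}(X)^{1/(k+24000)} .\qquad\square$$

Varying the number of copies of $K$ gives two further statements. Call a sequence of $k$–complexes *dense* if $(f_0+\dots+f_{k-1})/f_k\to0$.

**Addendum**

1. *If $r\ge1$ and $k\ge6r-1$, there is a dense sequence of polyhedral $k$–complexes PL embedded in $S^{2k+1-r}$.*
2. *For every $k\ge2$ there is a dense sequence of polyhedral $k$–complexes having triangulations whose mod 2 van Kampen obstruction is zero.*

**Proof** In both $K$ and $Q$, the number of cells which are not top-dimensional, counting the empty cell, is at most $3/q$ times the number of top-dimensional cells. For a join of $s$ such factors the corresponding ratio is at most $(1+3/q)^s-1$. So any join with a fixed number of factors gives a dense sequence as $n\to\infty$.

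For (1) take $r$ copies of $K*K$ and $l=k+1-6r$ copies of $Q$. The join embeds in the sphere of dimension $11r+2l-1=2k+1-r$.

For (2) take one copy of $K$ and $k-2$ copies of $Q$. We have $w_T^4=0$, and $w_Q=0$ because $\bar D(Q)$ has dimension zero. By lemma 2.2 each copy of $Q$ raises the vanishing power by two, so $w^{2k}=0$ for the triangulated join. □

### Comparison with cyclic polytopes

Let $C(v,d)$ be the cyclic $d$–polytope with $v$ vertices. Say that a complex $X\subset S^{d-1}$ satisfies the *generalised upper bound inequalities* if, for all $j$ and $v$,
$$f_j(X)\le f_j(C(v,d))\quad\text{implies}\quad f_{j+1}(X)\le f_{j+1}(C(v,d)).$$

**5.2 Corollary** *The generalised upper bound inequalities fail for polyhedral complexes PL embedded in $S^{d-1}$, for every odd $d\ge11$ and every even $d\ge22$.*

**Proof** Put $k=\lfloor d/2\rfloor$. Part (1) of the addendum, with $r=1$ for odd $d$ and $r=2$ for even $d$, gives a dense sequence of $k$–complexes $X\subset S^{d-1}$.

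The polytope $C(v,d)$ has $\binom vk$ faces of dimension $k-1$ and $O(v^k)$ faces altogether [16, chapter 8]. Take the least $v>d$ with $f_{k-1}(X)\le\binom vk$. The inequality with $j=k-1$ would give $f_k(X)=O(v^k)=O(f_{k-1}(X))$, which contradicts density. □

**Remarks** (1) Triangulating the examples does not contradict $(*)$. The complex $T$ has $(p-2)N$ triangles but more than $(p-3)N$ edges, so the diagonals destroy the excess.

(2) The polygons have an unbounded number of sides, and the embeddings supplied by theorem 2.1 need not be linear on cells. The construction says nothing about cells of bounded size, or about complexes of convex cells in $\mathbb R^{2k}$.

## 6 Questions about dense complexes

The passage from a mod 2 statement to an embedding used two copies of $K$, and this is the source of the restriction $k\ge5$.

**Question 1** *Is $f_k/f_{k-1}$ bounded for polyhedral $k$–complexes embedded in $\mathbb R^{2k}$ when $k=2$, $3$ or $4$?*

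By part (2) of the addendum, a proof of such a bound would have to use more than the mod 2 van Kampen obstruction.

**Question 2** *What is the least dimension of a sphere which contains a dense sequence of polyhedral $k$–complexes?*

For simplicial complexes the answer is $2k+1$, by $(*)$ and general position. For polyhedral complexes part (1) of the addendum gives the upper bound $2k+1-\lfloor(k+1)/6\rfloor$.

Our examples have large codimension, so they leave untouched the form of Kalai's conjecture which compares the number of facets of a sphere with its other face numbers.

**Question 3** *Can the generalised upper bound inequalities, or Hinman's inequalities for shellable spheres [7], fail for a polyhedral decomposition of the whole sphere?*
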